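\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,paralist}
\usepackage[colorlinks=true]{hyperref}

\def\calO{{\mathcal O}}
\def\calJ{{\mathcal J}}
\def\calV{{\mathcal V}}
\def\calD{{\mathcal D}}
\def\bfA{{\bf A}}
\def\bfG{{\bf G}}
\def\bfN{{\bf N}}
\def\bfP{{\bf P}}
\def\bfQ{{\bf Q}}
\def\bfR{{\bf R}}
\def\bfZ{{\bf Z}}
\def\gta{{\mathfrak a}}
\def\gtm{{\mathfrak m}}
\def\gtp{{\mathfrak p}}
\def\oR{{\overline R}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\ini}{in}

\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[subsubsection]{Remark}

\begin{document}

\title[Polystable modification of threefolds]{Polystable modification of threefolds in residue characteristic at least five}
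\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\calO$ be a valuation ring of height one with algebraically closed fraction field and residue characteristic $p\ge5$. We prove that every variety over $\calO$ of relative dimension at most three has a polystable modification. In particular, threefolds over $p$-adic fields have potentially semistable reduction up to birational equivalence. We deduce that smooth rigid threefolds are covered by affinoids with polystable reduction. The proof combines a canonical sequence of weighted blowings up, whose centers compute a log canonical threshold, with a finiteness argument for discs on the line.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $\calO$ be a valuation ring of height one with algebraically closed fraction field $K$ and residue characteristic $p>0$. Adiprasito, Liu, Pak and Temkin \cite{ALPT} proved that log smooth models over $\calO$ can be subdivided into polystable ones. What remains is to produce a log smooth model in the first place. For this they had to pass to an alteration of degree $p^n$, which changes the function field. We show that for threefolds and $p\ge5$ a modification suffices.

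\subsection{Background}

\subsubsection{Polystable reduction}
An $\calO$-scheme is {\em polystable} if \'etale locally it is \'etale over a product of schemes $\Spec\calO[t_0,\dots,t_n]/(t_0\cdots t_l-\pi)$ with $0\ne\pi\in\calO$. The polystable reduction conjecture \cite[Conjecture 1.2.6]{ALPT} predicts that a flat $\calO$-scheme of finite type with smooth generic fiber has a polystable modification with the same generic fiber. Its birational form allows the generic fiber to be modified too.

In residue characteristic zero the problem is settled by \cite{ALPT}, \cite{ALT} and \cite{ATWrel}. In residue characteristic $p$ one has the theorem of Deligne and Mumford for curves \cite{DM}. In higher dimension, the general results that we know from the literature are the alteration theorems of de Jong, Gabber and Temkin, see \cite{dJ}, \cite{tame} and \cite[Theorem 5.2.19]{ALPT}.

\subsubsection{Resolution of singularities}
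Over a discrete valuation ring of residue characteristic zero, a regular model with normal crossings is log smooth. This can fail when $p$ divides the multiplicity of a component. A ramified base change repairs that component but creates singularities, whose resolution creates new components. So resolution alone is not known to yield log smooth models.

Cossart and Piltant \cite{CP} resolve schemes of absolute dimension three, whereas a model of a threefold has dimension four. Perry and Schreieder \cite{PS} sketch resolution over perfect fields of characteristic large relative to the dimension, and report an anonymous formalized proof in all positive characteristics. Those results concern varieties over a field. The only resolution theorem we use is embedded resolution of surfaces \cite{CJS}.

\subsubsection{Weighted centers}
In characteristic zero, one canonical weighted blowing up improves the worst singularities of an ideal \cite{ATW}, \cite{McQ}, and this extends to log schemes \cite{Quek}. For plane curves in any characteristic see \cite{AQS}. The weights in these works are optimized lexicographically. In characteristic $p$ this choice fails already for $x^p+zy^p$: it gives a point as the center, although the surface has the same singularity at every closed point of the $z$-axis.

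\subsection{Main results}

\subsubsection{The modification theorem}
In the three statements below, the residue characteristic of $\calO$ is $p\ge5$. The characteristic of $K$ can be $0$ or $p$.

\begin{theor}\label{main}
Let $X$ be an integral separated flat $\calO$-scheme of finite presentation with $\dim X_\eta\le3$. Then there is a proper birational morphism $X'\to X$ with $X'$ polystable over $\calO$.
\end{theor}

\begin{rem}
\begin{compactenum}[(i)]
\item If $X$ comes from a discrete valuation ring, then $X'$ is defined over a finite extension. After a further extension, the subdivision theorem of \cite{KKMS} makes it regular and semistable.
\item The theorem establishes the birational form of the conjecture. Our proof modifies the generic fiber even when it is smooth, so we do not obtain the full conjecture for threefolds.
\end{compactenum}
\end{rem}

\subsubsection{Applications}
The following two results do not change the generic fiber.

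\begin{theor}\label{cofinal}
Let $X$ be a proper flat $\calO$-scheme whose generic fiber is smooth of dimension at most three and has some proper polystable model. Then $X$ has a polystable modification with the same generic fiber.
\end{theor}

\begin{cor}\label{lu}
Assume that $K$ is complete. Then any quasi-compact smooth rigid space over $K$ of dimension at most three is a finite union of affinoid domains with polystable formal models.
\end{cor}

Temkin \cite{altered} obtains such charts in any dimension, but only on a quasi-\'etale covering.

\subsubsection{The method}
The proof has three parts.

First, for an ideal in three variables we minimize the sum of the weights. We prove that the resulting center computes a log canonical threshold, over any residue field. Semicontinuity of dimensions of arc spaces then shows that singularities improve. The prototype is Kawakita's theorem on smooth surfaces \cite{Kaw}. The arc space method is that of \cite{ELM} and \cite{Zhu}, and the estimate which requires $p\ge5$ is a variant of Moh's bound \cite{Moh}.

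Second, we extend the center in the logarithmic directions by Hironaka's preparation of polyhedra \cite{Hir}. Since the value group is dense, we need a best approximation theorem. It plays the role that Epp's theorem \cite{Epp} plays for a single component.

These two parts resolve a hypersurface in a family of fourfolds outside finitely many points of the special fiber, which we call holes. Third, we map the fourfold to a line and choose a model of the line for which no holes occur. The use of a spherically complete ground field here recalls finiteness proofs for $p$-adic differential equations \cite{PP}.

\subsubsection{Future directions}
Only the first part uses $p\ge5$, and its invariant does fail for $p=2$. Over a field with $p$-basis $\psi$, the polynomial $x^2+\psi(y^2+\psi z^2)^2$ has optimal weights $(1,\frac12,\frac12)$. After blowing up it acquires a singularity $x'^2+u^3$, whose weights have a smaller sum. The primes $2$ and $3$, and dimensions above three, require a different local theory.

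\subsection{Structure of the paper}
Section~\ref{locsec} studies centers on smooth varieties. Section~\ref{torsec} extends them to toroidal schemes over a valuation ring. Section~\ref{seqsec} constructs the canonical sequence of blowings up. In Section~\ref{lastsec} we remove the holes and prove the main results.

\section{Centers on smooth varieties}\label{locsec}
In this section varieties are smooth over an algebraically closed field $k$ of characteristic different from $2$ and $3$. Coordinates are chosen \'etale locally.

\subsection{Valuations and arcs}

\subsubsection{Log discrepancies}
A {\em divisorial valuation} is $v=\lambda\ord_E$ with $\lambda\in\bfQ_{\ge0}$, and $A(v)$ is its log discrepancy. Its {\em support} is the closure of the point at which it is centered. A monomial valuation $w$ with weights $w_1,\dots,w_n$ has $A(w)=|w|=\sum w_i$.

Let $V_1\to V$ be smooth, let $s=0$ be a divisor smooth over $V$, and let $v'$ be the restriction to $V$ of a divisorial valuation $v$ on $V_1$. Then
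\begin{equation}\label{restr}
A(v)\ge A(v')+v(s),
\end{equation}
with equality only if $v$ is the monomial extension of $v'$ with the given value on $s$. To see this, pull back a model on which $v'$ is a divisor.

\subsubsection{Deformation to the normal cone}
Let $w$ be monomial in $x_1,\dots,x_n$ with support $Y$, and let $N$ be a common denominator of the weights. Adjoining $s$ and $x_i'=x_i/s^{Nw_i}$ to $\calO_V$ gives a variety $\widetilde V$ with a $\bfG_m$-action. Its fiber $s=0$ is $\bfA^n\times Y$. We call $x'=0$ the {\em vertex}.

Given $v$ on $V$, set $\sigma=\min v(x_i)/w_i$ and let $\tilde v$ be the monomial extension with $\tilde v(s)=\sigma/N$. It is centered at an invariant point of $\widetilde V$ outside the vertex. The Jacobian of $\widetilde V\to V\times\bfA^1$ is $s^{N|w|}$, so
\begin{equation}\label{cone}
A(v)=\sigma|w|+A(\tilde v)-\tilde v(s).
\end{equation}

\subsubsection{Specialization}
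We use the following theorem, valid in any characteristic \cite{Zhu}: the order of vanishing along an irreducible closed cylinder in the arc space of a smooth variety is a divisorial valuation, whose log discrepancy is at most the codimension of the cylinder.

\begin{lem}\label{arcs}
Let $\calV\to S$ be a smooth morphism of schemes. Let $V'$ be the preimage of a locally closed subscheme which is a smooth variety over some algebraically closed field, and let $V_0$ be the fiber over a point with residue field $k$. Let $\zeta\in V'$ specialize to $o\in V_0$, and let $w'$ be a monomial valuation at $\zeta$ with rational weights. Then there is a divisorial valuation $v$ on $V_0$, whose support contains $o$, such that:
\begin{compactenum}[(i)]
\item $A(v)\le|w'|$, and $v(g|_{V_0})\ge w'(g|_{V'})$ for all $g\in\calO_{\calV,o}$.
\item Suppose that $\calV$ is a $k$-variety mapping to a smooth variety $T$. If $A(v)=|w'|$ and $v$ is monomial with support smooth over $T$, then the support of $w'$ is generically smooth over $T$.
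\end{compactenum}
\end{lem}
\begin{proof}
Scale the positive weights $w_i'$ to be integers greater than one. In a space of relative jets of large order, the conditions $\ord x_i'\ge w_i'$ are $|w'|$ equations. Take a component of their zero set through the constant jet at $\zeta$, and the closure of its image in the jet space of $\calV/S$. By semicontinuity of fiber dimension, this closure meets the jet space of $V_0$ in a set with a component of codimension at most $|w'|$ through the constant jet at $o$. Let $v$ be the valuation of the corresponding cylinder. Truncation of jets is flat, so every closed condition $\ord g\ge w'(g)$ passes to the limit. This proves (i).

In (ii), the cylinder lies in the contact locus of $v$ and has the same codimension, so they coincide. Hence its $1$-jets dominate the tangent bundle of $T$. They are limits of vectors tangent to the support of $w'$, so those vectors dominate it too.
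\end{proof}

\subsection{Optimal centers}

\subsubsection{Deformations of forms}\label{forms}
Fix positive rational weights $w_i$ on $x_1,\dots,x_n$ and an integer $m>0$. The {\em deficit} of $x^\alpha$ is $m-w(\alpha)$. Let $U$ be the unipotent group of substitutions
$$x_i\mapsto x_i+\sum_{w(\alpha)<w_i}u_{i\alpha}x^\alpha.$$
We write its coordinates as $u_j$ and give $u_j=u_{i\alpha}$ the weight $d_j=w_i-w(\alpha)$.

Let $F$ be a finite tuple of homogeneous polynomials of degree $m$ over a field $L$. A {\em deformation} of $F$ is obtained by adding terms of positive deficit. It is {\em trivial} if it lies in the orbit $U(L)F$. We call $F$ {\em anisotropic} if its stabilizer in $U(L)$ is trivial. This property can be lost over an inseparable extension.

\begin{lem}\label{sep}
Let $F$ be anisotropic and let $L'/L$ be separable. Then $F$ is anisotropic over $L'$, and a deformation over $L$ which is trivial over $L'$ is trivial over $L$.
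\end{lem}
\begin{proof}
A scheme of finite type with an $L'$-point has a point over the separable closure $L^s$, so we can assume that $L'=L^s$. The closure of the set of $L^s$-points of the stabilizer is a smooth $L$-group preserved by a contracting $\bfG_m$-action. So it is an affine space over $L$, and hence a point. The second claim follows by Galois descent.
\end{proof}

\subsubsection{The invariant}
Let $\xi\in V$ be a point of codimension at most three, not necessarily closed, and let $I$ be an ideal of order $0<m<\infty$ at $\xi$. A {\em center} at $\xi$ is a valuation $w$ which is monomial in a part $x_1,\dots,x_n$ of a regular system of parameters of $\calO^{sh}_{V,\xi}$, with largest weight $1$. Padding by zeros, we write the weights as $(1,a,b)$ with $1\ge a\ge b\ge0$. The center is {\em admissible} if $w(I)\ge m$. It is {\em optimal} if, among admissible centers, $(a+b,a)$ is lexicographically smallest. In this case we set
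$$\inv(\xi)=\inv(I,\xi)=(m,-a-b,-a).$$
For $m\in\{0,\infty\}$ we set $\inv(\xi)=(m,0,0)$. Invariants are ordered lexicographically.

\begin{lem}\label{wellorder}
An optimal center exists and has rational weights. The set of all values of $\inv$ is well ordered.
\end{lem}
\begin{proof}
Let $w$ be a limit of admissible weights. For every $l$, in suitable coordinates $I$ lies in the sum of $\gtm_\xi^l$ and the ideal generated by the monomials of $w$-weight at least $m$. By strong Artin approximation \cite{Pop}, $w$ is admissible in some coordinates. So an optimum exists.

In fixed coordinates, the optimum solves a rational linear program in $(a,b)$. It is determined by $1\ge a\ge b\ge0$ and two constraints $w(\alpha)\ge m$, $w(\alpha')\ge m$. By Dickson's lemma, any infinite sequence of optima with the same $m$ has a subsequence along which $\alpha$ and $\alpha'$ are componentwise non-decreasing. Along it $\inv$ is non-decreasing.
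\end{proof}

\subsubsection{The graded model}
Let $w$ be admissible. Set $\oR=\calO^{sh}_{V,\xi}/(x_1,\dots,x_n)$, and let $F$ be the tuple in $\oR[x_1,\dots,x_n]$ of the degree $m$ parts of generators of $I$. Since $I$ has order $m$, after a linear change of the variables of weight one we can assume that some member $f$ of $F$ is monic of degree $m$ in $x_1$.

Let $\gta$ be the set of pairs $(g,m-l)$, where $g$ is a Hasse derivative of order $l<m$ of a member of $F$ in the variables of weight one. Set $v(\gta)=\min v(g)/d$ over $(g,d)\in\gta$. We use the same notation for $I$ and for deformations of $F$. An operator of order $l$ lowers the value of a center by at most $l$. So any admissible center $w'$ at a point of order $m$ satisfies $w'(\gta)\ge1$.

\subsubsection{Directions}\label{directions}
Set $S=\oR[x_2,\dots,x_n]$. A {\em direction} is a homogeneous prime $\gtp\subset S$ of height one which does not contain all elements of positive degree. Its {\em slope} is
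$$\mu_\gtp=\sup_{h\in S_\gtp}\ord_\gtp\gta(h),$$
where $\gta(h)$ is obtained by substituting $x_1=h$. For $n=1$ there are no directions. For $n=2$ there is one only if $\oR$ is a discrete valuation ring, and then it is generated by a uniformizer $\phi$, of weight zero. In this case, and when $n=3$ and $\gtp$ is generated by a member $\phi$ of a homogeneous coordinate system of $S$, we speak of a {\em coordinate direction}.

For a coordinate direction it suffices to use homogeneous $h\in S$ of degree one. Indeed, let $h$ be such, and let $\mu=\ord_\gtp\gta(h)<\ord_\gtp\gta(h')$. Since $f$ is monic, $\ord_\gtp(h'-h)=\mu$. The leading coefficient of $h'-h$ is the unique root of a monic homogeneous polynomial over the normal ring $S/\gtp$. So it lifts to a homogeneous element of $S$, which improves $h$.

We call $w$ {\em stable} if the following two conditions hold:
\begin{compactenum}[(S1)]
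\item If $n\ge2$, the polynomials in $\gta$ have no common root $x_1\in\Frac S$.
\item Every direction satisfies $(a+b)\mu_\gtp\le1$. Equality holds only if $n=3$ and $\gtp$ is generated by a coordinate of weight $a$.
\end{compactenum}

\begin{lem}\label{stable}
An optimal center is stable.
\end{lem}
\begin{proof}
Suppose that weights $w'$ in homogeneous coordinates satisfy $w'(F)\ge m$. Lift these coordinates. For small $\varepsilon>0$ the valuation $(1-\varepsilon)w+\varepsilon w'$ is at least $m$ on $I$, so it is an admissible center if its weights are at most one.

If (S1) fails, the root is a homogeneous element of $S$, and $w'=(1,0,0)$ contradicts optimality. Let $\gtp=(\phi)$ be a coordinate direction with $\ord_\gtp\gta(h)=\mu>0$ for a homogeneous $h$. Let $w'$ give weight $1$ to $x_1-h$, weight $1/\mu$ to $\phi$, and weight $0$ to the third coordinate. Then $w'(F)\ge m$. If $w(\phi)<1$, optimality gives $1/\mu\ge a+b$. It gives strict inequality if $w(\phi)<a$, since otherwise we could lower $a$ keeping $a+b$ fixed. If $w(\phi)=1$, then $\gta$ contains the derivatives in $\phi$, so $F\subset(x_1-h,\phi)^m$. Then $w'=(1,1,0)$ contradicts optimality.

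It remains to treat the other directions. Here $S=\kappa[y,z]$ with $\kappa$ separably closed. Write $a/b=\alpha/\beta$ in lowest terms. Then $\gtp=(y^{\beta q'}-\lambda z^{\alpha q'})$, where $q'$ is a power of the characteristic exponent and $\beta q'>1$. Its degree $e$ satisfies
$$\frac{a+b}{e}=\frac1{q'}\left(\frac1\alpha+\frac1\beta\right)\le\frac56.$$
Let $\mu=\ord_\gtp\gta(h)$. Every root $r$ of $f$ satisfies $\ord_\gtp(r-h)\ge\mu$.

If the polynomials in $\gta$ have no common root in an algebraic closure, take a linear combination $g$ of their powers, homogeneous of some degree $d$, which vanishes at no root of $f$. The resultant of $f$ and $g$ is non-zero, has degree $md$, and has order at least $md\mu$ at $\gtp$. So $\mu\le1/e$, and we are done.

Otherwise $f$ is a power of $x_1^q-H$, where $H\in S$ has degree $q$ and is not a $p$-th power. By (S1), the characteristic $p$ is positive and $q\ge5$. Some derivation $\partial$ among $\partial_y$, $\partial_z$ and the derivations of $\kappa$ does not kill $H$. Since $\partial H=\partial(H-h^q)$, we get $(q\mu-1)e\le q$. Therefore
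$$(a+b)\mu\le\frac1{q'}\left(\frac1\alpha+\frac1\beta\right)+\frac15\left(1+\frac\beta\alpha\right).$$
For $q'>1$ this is at most $\frac45$. For $q'=1$ it is at most $\frac7{12}+\frac25$ if $\beta\ge3$, and at most $\frac7{10}+\frac7{25}$ if $\beta=2$ and $\alpha\ge5$. All three numbers are less than one.

In the last case we can scale so that $\gtp=(y^2-z^3)$. The derivations of $\kappa$, together with $3y\partial_y+2z\partial_z$ and $3z^2\partial_y+2y\partial_z$, generically span all derivations. They preserve $\gtp$ and raise degrees by at most $e/6$. Hence $q\mu e\le q+e/6$, and $(a+b)\mu\le\frac56+\frac53\cdot\frac1{30}<1$.
\end{proof}

\subsection{The log canonical threshold}
In the rest of this section $w$ is a stable admissible center and $c=|w|\le3$.

\begin{lem}\label{surface}
Let $\gtp$ be a direction and let $v\ne0$ be a divisorial valuation centered on $\Spec S_\gtp[x_1]$. Then $A(v)\ge c\,v(\gta)$. Equality holds only if $(a+b)\mu_\gtp=1$ and $v$ is monomial with weights proportional to $(\mu_\gtp,1)$ on $x_1-h$ and a generator of $\gtp$, where $h$ attains $\mu_\gtp$. For valuations centered on $\Spec(\Frac S)[x_1]$ the inequality is strict if $n\ge2$.
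\end{lem}
\begin{proof}
Over a field, a common root of $\gta$ is an $m$-fold root of $f$. If the root is not rational, it is purely inseparable, and $f$ has order at most $m/5$ at that point. With (S1), this treats valuations centered over the generic point of $S$.

Let $v$ be centered over $\gtp$ with $v(\gta)>0$. Translate so that $h=0$, and set $\mu=\mu_\gtp$. Apply \eqref{cone} to the weights $(\mu,1)$. Then $\sigma>0$, because $f$ is monic, and
$$A(v)-c\,v(\gta)=\sigma\bigl(1-(a+b)\mu\bigr)+\bigl[A(\tilde v)-\tilde v(s)-c\,\tilde v(\gta')\bigr],$$
where $\gta'$ is the transform of $\gta$. The valuation $\tilde v$ is centered at a point of codimension at most two on $s=0$. By maximality of $\mu$, the restriction of $\gta'$ to $s=0$ has no rational common root. So if $\tilde v(\gta')>0$, the transform $f'$ has order $l\le m/5$ on $s=0$ at this point. Inversion of adjunction on a regular surface gives $A(\tilde v)-\tilde v(s)\ge\tilde v(f')/l\ge5\tilde v(\gta')$, and the bracket is positive. If $\tilde v(\gta')=0$, the bracket is non-negative, and it vanishes only for multiples of $\ord_s$.
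\end{proof}

\begin{prop}\label{lct}
Let $T$ be smooth over $\oR$, and let $v$ be a divisorial valuation centered on $\bfA^n\times T$ with $v(\gta)\ge1$. Then $A(v)\ge c$. If equality holds, then $v$ is monomial in a homogeneous coordinate system of $\oR[x_1,\dots,x_n]$ and trivial on $T$. In addition, either $v=w$, or $n=3$ and $v(x_i)<b$ for some $i$.
\end{prop}
\begin{proof}
Apply \eqref{cone} to $w$. Since $\gta$ is homogeneous, its transform is $\gta$ itself, written in the variables $x'$. Let $v'$ be the restriction of $\tilde v$ to $\oR[x']$. By \eqref{restr},
$$A(v)-c\,v(\gta)\ge A(v')-c\,v'(\gta).$$
The valuation $v'$ is centered at an invariant point outside the vertex. If $v'(\gta)>0$, this point lies over a direction or over the generic point of $S$, since $f$ is monic. So the right side is non-negative by Lemma~\ref{surface}.

Suppose that equality holds. If $v'=0$, then $v=w$. Otherwise (S2) and \S\ref{directions} show that $n=3$ and that $v$ is monomial in homogeneous coordinates, with weights $\sigma(1,a,b)+(1-\sigma)(1,a+b,0)$ for some $\sigma<1$.
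\end{proof}

\subsection{Rigidity}

\begin{theor}\label{local}
Let $w$ be a stable admissible center at $\xi$.
\begin{compactenum}[(i)]
\item Let $V_1\to V$ be smooth and let $\zeta$ be a point over $\xi$ of codimension at most three. Then the pullback of $w$ is the unique optimal center at $\zeta$. In particular, $w$ is the unique optimal center at $\xi$.
\item $F$ is anisotropic over $\Frac\oR$.
\item Let $T$ be integral and smooth over $\oR$, and let $F'$ be a deformation of $F$ over $T$. Suppose that $\inv(F',\zeta)\ge\inv(\xi)$ at a point $\zeta\in\bfA^n\times T$ of codimension at most three. Then $F'$ is trivial over $k(T)$. If $F'=F$, then $\zeta$ lies in the vertex.
\item If a deformation with coefficients in $\oR$ is trivial over $\Frac\oR$, then it lies in $U(\oR)F$.
\end{compactenum}
\end{theor}
\begin{proof}
(i) Let $w'=(1,a',b')$ be optimal at $\zeta$, so that $(a'+b',a')\le(a+b,a)$. Apply Lemma~\ref{arcs} to the deformation to the normal cone of $w$. We get $v$ with $v(\gta)\ge1$ and $A(v)\le|w'|\le c$. By Proposition~\ref{lct} equalities hold, and hence $b'\ge b$. If $n=3$, then $v(x_i)\ge w'(x_i)\ge b$. So $v=w$ in all cases, and $w(g)\ge w'(g)$ for all $g$. The contact loci of $w$ and $w'$ are thus nested and of equal codimension, so $w=w'$.

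(ii) Suppose that $u$ fixes $F$. The valuation with weights $w_i$ on $u(x_i)=x_i+h_i$ gives equality in Proposition~\ref{lct}, so it is $\bfG_m$-invariant. Each homogeneous component of $h_i$ then has value at least $w_i$. But the value of a non-zero polynomial is at most its degree. So $h_i=0$.

(iii) Since $f$ is monic, the order at $\zeta$ is exactly $m$. Let $w'$ be optimal there, with support $Y'$. Degenerate $F'$ to $F$ by $\bfG_m$ and apply Lemma~\ref{arcs}. We get $v$ with $A(v)\le|w'|$ and $v(g^{top})\ge w'(g)$ for all polynomials $g$, where $g^{top}$ is the part of highest degree. As before, $A(v)=|w'|=c$ and $b'\ge b$.

By Lemma~\ref{arcs}(ii), $Y'$ is generically smooth over $T$, so $w'$ has at most $n$ positive weights. Since $|w'|=c$ and $b'\ge b$, it has exactly $n$. Thus $Y'\to T$ is generically \'etale. By Lemma~\ref{sep} we can assume that $Y'$ is a section $x=x^0$, and we repeat the argument at its generic point. Taking $g=x_i-x_i^0$ gives $v(x_i)\ge b'\ge b$, so $v=w$. Therefore $w'$ has the same weights as $w$, and $w'(g)\le\deg g$ for all $g\ne0$.

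So polynomials of degree less than $t$ inject into $k(T)[x]/\{w'\ge t\}$. The dimensions agree, so they also surject. Hence there are $h_i$ of degree less than $w_i$ with $w'(x_i+h_i)\ge w_i$, and the same dimension count shows that $w'$ is monomial in the $x_i+h_i$. In these coordinates $F'$ has no terms of positive deficit, so it is trivial. If $F'=F$, then $h_i=0$ by (ii).

(iv) For $n=3$ the ring $\oR$ is a field, and for $n=1$ the claim holds because $f$ is monic. Let $n=2$ and let $\oR$ be a discrete valuation ring. The trivializing coordinates are centered at a point $x^0$ over $\Frac\oR$. If $x^0$ is not integral, its orbit in the degeneration to $F$ specializes to a point $o$ outside the vertex. Lemma~\ref{arcs} and Proposition~\ref{lct} then show that the support of $w$ contains $o$, which is false. So we can translate $x^0$ to the origin. The remaining substitution is $x_1\mapsto x_1+h(x_2)$, and $h$ is integral, being a difference of roots of monic polynomials.
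\end{proof}

\begin{cor}\label{constr}
\begin{compactenum}[(i)]
\item An admissible center with $n=2$ is optimal if $F$ has order less than $m$ outside the vertex. The converse holds if $\xi$ has codimension two.
\item The function $\inv$ is constructible on the set of points of codimension at most three.
\end{compactenum}
\end{cor}
\begin{proof}
A rational common root, or a direction of slope at least one, produces a point of order $m$ outside the vertex. This gives the first claim of (i). In codimension two, such a point would lie on a curve of order $m$, whose invariant $(m,0,0)$ contradicts Theorem~\ref{local}(iii).

For (ii), we must see that $\inv$ is constant on a dense open subset of the closure of a point of codimension at most two. This is clear if $m\in\{0,\infty\}$ or $n=1$. For $n=2$, the condition in (i) is open along the support.
\end{proof}

\section{Centers on toroidal schemes}\label{torsec}
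From now on, until \S\ref{descent}, $\calO$ is the valuation ring of an algebraically closed, spherically complete field $C$ with value group $\bfR$ and residue field $k$ of characteristic $p\ge5$. We fix a multiplicative section $r\mapsto\pi^r$ of the valuation.

\subsection{Best approximations}
Here we keep the notation of \S\ref{forms}. Only anisotropy of $F$ is used.

\subsubsection{Depth}
Let $V$ be a henselian valuation ring with valuation $v$ and maximal ideal $\gtm$. Let $f$ be a tuple in the henselization of $V[x]$ at $(\gtm,x)$. Assume that its reduction has no terms of positive deficit, and that the degree $m$ part $F$ of the reduction is anisotropic. If $c_\alpha$ are the Taylor coefficients of $f$ and $u\in U(\gtm)$, set
$$\dep f=\min_{w(\alpha)<m}\frac{v(c_\alpha)}{m-w(\alpha)},\qquad \dep u=\min_j\frac{v(u_j)}{d_j}.$$
For $0<\gamma\le\dep f$, the terms with $v(c_\alpha)=(m-w(\alpha))\gamma$ define a deformation $\ini_\gamma f$ of $F$ over the graded ring of $V$. Its coefficients lie in a polynomial ring in one homogeneous element over the residue field. One defines $\ini_\gamma u$ similarly.

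\begin{lem}\label{compare}
Let $\gamma=\min(\dep f,\dep u)$. Then $\dep(uf)\ge\gamma$. If the inequality is strict, then $\dep f=\dep u$ and $\ini_\gamma f$ is trivial. Consequently, a tuple $f$ of finite depth $\gamma$ has maximal depth in its orbit if and only if $\ini_\gamma f$ is non-trivial.
\end{lem}
\begin{proof}
Expanding gives $\ini_\gamma(uf)=(\ini_\gamma u)(\ini_\gamma f)$. If this equals $F$, then by anisotropy $\ini_\gamma u=1$ if and only if $\ini_\gamma f=F$. For the last claim, a trivializing element is unique, hence homogeneous, and so lifts to $U(\gtm)$.
\end{proof}

If $f$ consists of polynomials of degree at most $m$, the same proof applies to all $u\in U(\Frac V)$.

\subsubsection{Recovering a substitution}
The stabilizer of $F$ can have positive dimension, so $u$ need not be algebraic over the coefficients of $uF$. However, it can be recovered from their derivatives.

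\begin{lem}\label{formula}
Let $L$ be separable algebraic over $k(\psi_1,\dots,\psi_l)$ and let $F$ be anisotropic over $L$. Then there are a power $q$ of $p$ and polynomials $\Psi_j$ over $L$ with the following property. For any $k$-algebra $\Lambda$ and any $u\in U(L\otimes_k\Lambda)$, the element $u_j^q$ is the value of $\Psi_j$ on the Hasse derivatives in $\psi$ of the coefficients of positive deficit of $uF$. If these are weighted by deficit, $\Psi_j$ is homogeneous of weight $qd_j$.
\end{lem}
\begin{proof}
Embed $L$ into $L[[\delta]]$ by $\psi\mapsto\psi+\delta$. The unipotent group $U_J$ of $J$-jets of $U$ in $\delta$ acts on $J$-jets of tuples. Let $H_J$ be the reduced stabilizer of the jet of $F$ over $\overline L$. In each $U_{J'}$ the images of the $H_J$ stabilize as $J$ grows. So an element of the stable image in $U$ lifts to an element of $U(\overline L[[\delta]])$ fixing $F$. The fraction field of $\overline L[[\delta]]$ is separable over $L$, so this element is trivial by Lemma~\ref{sep}.

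Thus, for large $J$, the function $u_j$ descends to $U_J/H_J$, and some $u_j^q$ descends to the orbit. Orbits of unipotent groups on affine varieties are closed \cite{Ros}, so $u_j^q$ is the restriction of a polynomial. Take its homogeneous part, and descend to $L$ by linear algebra.
\end{proof}

\subsubsection{Monomial valuation rings}
Consider a valuation on $k(t_1,\dots,t_l)$ or $C(t_1,\dots,t_l)$, of any rank, for which the value of a polynomial is the minimum of the values of its terms. It is trivial on $k$, and either trivial or the given valuation on $C$. A henselian local ring ind-\'etale over its valuation ring will be called {\em monomial}. Such rings have finite rank, and their localizations and quotients by primes are monomial.

\begin{prop}\label{best}
If $V$ is monomial, then $\dep(uf)$ attains a maximum, possibly infinite, on $U(\gtm)$.
\end{prop}
\begin{proof}
Suppose that the deficits of all terms of $f$ lie in $e\bfZ$, where $e\in\bfQ_{>0}$. We prove more generally that the maximum is attained on the subgroup $U_e$ defined by $u_j=0$ for $d_j\notin e\bfZ$.

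{\em Step 1. Reduction to rank one.} Let the rank be at least two and let $\gtp$ be the prime of height one. If no $uf$ has positive depth over $V_\gtp$, the problem is the same as over $V/\gtp$, and we use induction on the rank. Otherwise we can assume that $f$ has positive depth over $V_\gtp$. Its degree $m$ part modulo $\gtp$ is anisotropic by Lemma~\ref{compare}. By the rank one case we can assume that its depth $\bar\gamma$ over $V_\gtp$ is maximal. If $\bar\gamma=\infty$, we are done.

Otherwise only substitutions of depth at least $\bar\gamma$ over $V_\gtp$ matter. Let $e'$ be the least multiple of $e$ such that $e'\bar\gamma$ is the value of some $\nu\in V_\gtp$, and choose $\nu$ with $v(\nu)<e'\dep f$. Divide each coefficient of deficit $d\in e'\bfN$ by $\nu^{d/e'}$, discard the others, and reduce modulo $\gtp$. This gives an equivalent problem for $U_{e'}$ over $V/\gtp$, and induction applies.

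{\em Step 2. Unbounded depth.} Let the rank be one. The completion of $\Frac V$ is separable over it, because the derivations $t_i\partial_{t_i}$ are continuous. So by \cite{MB}, a finitely presented $V$-scheme with points modulo all non-zero ideals has a $V$-point. The tuple $f$ is defined on an \'etale neighborhood, so the condition $\dep(uf)=\infty$ is a finite system of equations, in which we require the $u_j$ to be divisible by a fixed suitable element of $\gtm$. If the depths are unbounded, this system has a solution.

{\em Step 3. Truncation.} We can now assume that the supremum is finite and the value group $\Gamma$ is dense. Let $L$ be the residue field. For small $\varepsilon>0$, formal smoothness identifies $V/\{v\ge\varepsilon\}$ with $L[\Gamma_{\ge0}]/(\Gamma_{\ge\varepsilon})$ if $v$ is trivial on the constants. Otherwise it identifies this ring with $L\otimes_k\Lambda$, where $\Lambda=\calO/\pi^\varepsilon$. Take $\varepsilon<e\dep f$ so small that the degree $m$ part of $f$ becomes $F$.

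Pass to a member of the orbit whose depth is close to the supremum, and rescale the variables by nearly this depth. Modulo $\{v\ge\varepsilon\}$ we get $f=F+f^-$, where $f^-$ has positive deficit. The remaining supremum $\delta$ can be made arbitrarily small, with $\varepsilon$ fixed. We can therefore work in the truncated ring.

If $v$ is trivial on the constants, then $\Gamma$ is a lattice. Let $\Pi\subset\Gamma\otimes\bfR$ be the convex hull of the exponents of $f^-$, each divided by its deficit. If the depth is not maximal, a substitution with monomial coefficients removes the initial terms. It increases the depth and does not enlarge $\Pi$. As $\Pi$ has finitely many points with bounded denominators, the process stops.

{\em Step 4. A degree bound.} In the remaining case, take $q$ from Lemma~\ref{formula} and arrange that $m\delta<\varepsilon$ and $qd_j\delta<\varepsilon$ for all $j$. Choose a subring $R_0\subset L$, \'etale over $k[\psi]$, over which $F$, $f^-$ and the $\Psi_j$ are defined. We claim that there is a finite-dimensional $k$-space $E\subset R_0$ such that any depth $\gamma$ attained over $R_0\otimes\Lambda$ is reached with all $u_j\in E\otimes\Lambda$.

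Multiply $u$ by substitutions of depth at least $\gamma$, in order of increasing $d_j$. In this way we can achieve that $u_j=\sum_ir_{ji}\otimes\lambda_{ji}$ with the $\lambda_{ji}$ linearly independent modulo $\pi^{d_j\gamma}$. As $k$ is perfect, the $\lambda_{ji}^q$ are independent modulo $\pi^{qd_j\gamma}$. Since $uf=uF+uf^-$ has depth at least $\gamma$,
$$u_j^q\equiv\Psi_j(uF)-\Psi_j(uF+uf^-)\pmod{\pi^{qd_j\gamma}}.$$
The right side is a fixed differential polynomial in the coordinates of $u$, whose terms have weight at most $qd_j-e$. Each $r_{ji}^q$ lies in the $k$-span of the coefficients of its value.

Fix a normal projective compactification of $\Spec R_0$. Let $M$ be the maximum of the pole orders of the $r_{ji}$ along the boundary, divided by $d_j$. A Hasse derivative raises pole orders by a bounded amount. So for an index $j$ attaining $M$ we get $qd_jM\le(qd_j-e)M+c_0$, with $c_0$ independent of $u$. This bounds $M$ and proves the claim.

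On $E\otimes\calO$ the depth is a minimum of multiples of valuations of finitely many polynomials. By the maximum principle, the supremum of depths over $R_0\otimes\Lambda$ is attained. If it were less than $\delta$, the initial deformation there would be trivial over $L$, by Lemma~\ref{compare}. By Lemma~\ref{formula} and normality of $R_0$, it would be trivial over $R_0$, and the depth could be increased. So $\delta$ is attained.
\end{proof}

\subsection{Prepared centers}

\subsubsection{Toroidal schemes}\label{toroidal}
Let $P$ be an $\bfR_{\ge0}$-toric monoid in the sense of \cite{ALPT}, and let $\calO[P]$ be its algebra, with $r\in\bfR_{\ge0}$ identified with $\pi^r$. A {\em toroidal scheme} is a finitely presented $\calO$-scheme $B$ with an open subset $B^\circ$, which locally admits a smooth morphism to some $\Spec\calO[P]$ such that $B^\circ$ is the preimage of the generic torus. We call $B\setminus B^\circ$ the {\em boundary}. Its strata are smooth varieties over $k$ or over $C$.

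At a boundary point $\xi$ we take $P$ sharp, so that the stratum is defined by the maximal ideal $\gtm_P$. If $\xi$ lies in the generic fiber, $\calO[P]$ is to be read as $C[P]$. If $\xi$ has codimension at most three in its stratum and $I$ is a finitely generated ideal, we define $\inv(\xi)$ by restricting $I$ to the stratum.

Lift the coordinates $x_1,\dots,x_n$ of the optimal center and complete them to \'etale coordinates over $\calO[P]$. Then $\calO^{sh}_{B,\xi}$ is the henselization of $R[x]$, where $R$ is a strictly henselian ring, essentially smooth over $\calO[P]$, with $R/\gtm_PR=\oR$. If $I$ vanishes on the stratum, we take $n=0$, $m=1$ and $F=0$.

An {\em order} is a total order on $P^{gp}$ for which $P$ is non-negative. It defines a valuation on $R$ with residue field $\Frac\oR$, whose henselized valuation ring is monomial. We use two usual consequences of flatness over $\calO[P]$. First, an element of $R$ has a Newton polyhedron with finitely many vertices, which computes all these valuations, and it lies in the monomial ideal of this polyhedron. Second, an ideal generated by monomials in $P$ and $x$ is determined by its stalks at the generic points of the intersections of its zero set with the strata.

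\subsubsection{Centers and their blowings up}\label{blowup}
A {\em center} at $\xi$ is given by lifts $x_i$, the weights $w$, and a polyhedron $\Delta\not\ni0$. Here $\Delta$ is the sum of the cone $P_\bfR$ and the convex hull of finitely many points of $P\otimes\bfQ_{\ge0}$, and it may be empty. Let $N$ be the least common denominator of the weights. For $d\in\frac1N\bfZ$, let $\calJ_d$ be generated by the monomials $x^\alpha$ with $w(\alpha)\ge d$, and by the monomials $\nu x^\alpha$ with $w(\alpha)<d$ and $\nu\in P\cap(d-w(\alpha))\Delta$. We identify the center with the filtration $\calJ$. It is {\em admissible} if $I\subset\calJ_m$.

Following \cite{Wlo}, we present the weighted blowing up by a scheme with a $\bfG_m$-action:
$$B'=\Spec\Bigl(\bigoplus_d\calJ_ds^{-Nd}\Bigr)\setminus V\Bigl(\bigoplus_{d>0}\calJ_ds^{-Nd}\Bigr),\qquad I'=s^{-Nm}I.$$
This is a smooth base change of an open subscheme of $\Spec\calO[P'][x']$, where $P'$ is generated by $P$, $s$ and the $\nu s^{-Nd}$ with $\nu\in d\Delta$. So $B'$ is toroidal, with $s=0$ added to the boundary.

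The strata of $s=0$ over the stratum of $\xi$ correspond to the compact faces $\Phi$ of $\Delta$. For $\Phi\ne\emptyset$ the stratum is $\bfA^n\times T$, where $T$ is a torus over $\oR$, and $I'$ restricts to a deformation $F_\Phi$ of $F$. For $\Phi=\emptyset$ it is the complement of the vertex in $\bfA^n_\oR$, and $I'$ restricts to $F$.

An admissible center is {\em prepared} if it restricts to the optimal center on the stratum and $F_\Phi$ is non-trivial over $k(T)$ for every $\Phi\ne\emptyset$. It suffices to check vertices: apply Lemma~\ref{compare} to $F_\Phi$ and a monomial order on $k(T)$.

\begin{theor}\label{prepared}
If $I\subset\gtm_\xi$, there is a unique prepared center in $\calO^{sh}_{B,\xi}$.
\end{theor}
\begin{proof}
Let $f$ be a tuple of generators of $I$. Given lifts $x$, the smallest admissible polyhedron $\Delta(x)$ is spanned by the Newton polyhedra of the $c_\alpha$, divided by their deficits. By Theorem~\ref{local}(ii) and Lemma~\ref{compare}, a center is prepared if and only if $\Delta=\Delta(x)$ and $f$ has maximal depth for every order.

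{\em Uniqueness.} Let $x'$ be other lifts of the optimal center. The quotient by the monomials in $x'$ of weight at least $t$ is free over $R$. By Nakayama's lemma, the monomials in $x$ of weight less than $t$ form a basis. So we can assume, without changing the second center, that $x'=u(x)$ with $u\in U(\gtm_PR)$. If both centers are prepared, then for every order the two depths agree and, by Lemma~\ref{compare}, do not exceed $\dep u$. Hence the polyhedra agree, $u_j$ lies in the ideal of $d_j\Delta$, and the centers coincide.

{\em Existence at the generic point of $\oR$.} For each order, Proposition~\ref{best} gives a substitution of maximal depth. It involves finitely many monomials, so it is defined for all nearby orders and has the same initial deformation for them. The space of orders is compact. Thus we get finitely many sharp toric monoids $P_i\supset P$, such that every order is non-negative on one of them, and substitutions $u_i$ of maximal depths $\gamma_i$ for these orders. Each $u_i$ is defined \'etale locally at the generic point of $\Spec\oR$ in $\Spec(R\otimes_{\calO[P]}\calO[P_i])$. We need one substitution over $R$ with $\Delta(x)\subset\gamma_i+(P_i)_\bfR$ for all $i$.

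{\em Noetherian approximation.} By \cite{dJ}, $\calO$ is a filtered union of regular local rings, essentially of finite type over $\bfZ$, in which any given finite set of non-zero elements eventually consists of monomials in regular parameters times units. Descend our finitely many data to such a ring. We obtain an excellent, strictly henselian, log regular ring $R_\lambda\to R$, with fine sharp monoids $P_\lambda\subset P_{i,\lambda}$, such that $\oR_\lambda\to\oR$ is faithfully flat. If $\xi$ is in the generic fiber, simply take $R_\lambda=R$.

{\em Preparation.} Consider $\Delta(x)$ over $R_\lambda$. If the deformation at a vertex is trivial over $\Frac\oR_\lambda$, then it is trivial over $\oR_\lambda$, by Theorem~\ref{local}(iv) and faithful flatness. Lifting the substitution removes this vertex and does not enlarge the polyhedron. Fix a positive degree function on $P_\lambda$, and always remove a trivial vertex of least degree. The vertices have bounded denominators. So the process stops or converges in the completion of $R_\lambda$, and in any bounded region there are eventually no trivial vertices.

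Let $v'$ be a monomial valuation given by an injective linear form, positive on $P_{i,\lambda}\setminus\{0\}$. If the $v'$-lowest vertex lies below $v'(\gamma_i)$, it is trivial by Lemma~\ref{compare}, applied to $u_i$, and by Lemma~\ref{sep}. Hence the limit polyhedron lies in $\{v'\ge v'(\gamma_i)\}$ for all $v'$, that is, in $\gamma_i+(P_{i,\lambda})_\bfR$. These inclusions say that finitely many coefficients lie in given monomial ideals. By Artin approximation \cite{Pop}, they are achieved by a substitution over $R_\lambda$.
\end{proof}

\section{The canonical sequence}\label{seqsec}

\subsection{Semicontinuity}

\subsubsection{Small points}
The {\em height} of a boundary point $\xi\in B$ is $\dim B^\circ$ minus the transcendence degree of $k(\xi)$ over $k$ or $C$, as appropriate. We call $\xi$ {\em small} if its height is at most four and its codimension in its stratum is at most three. The first condition implies the second unless the stratum is open in the special fiber. Boundary generizations of small points are small.

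\begin{prop}\label{usc}
Let $\xi\in V(I)$ be small, let $\calJ$ be its prepared center, and let $B'$ be the blowing up of $\Spec\calO^{sh}_{B,\xi}$ along $\calJ$.
\begin{compactenum}[(i)]
\item Every small point $\zeta'\in B'$ satisfies $\inv(I',\zeta')<\inv(\xi)$.
\item Let $\zeta$ be a boundary generization of $\xi$. If $\zeta\notin V(\calJ_m)$, then $\inv(\zeta)<\inv(\xi)$. Otherwise $\inv(\zeta)=\inv(\xi)$ and $\calJ$ is prepared at $\zeta$.
\end{compactenum}
\end{prop}
\begin{proof}
We use induction on $\inv(\xi)$, by Lemma~\ref{wellorder}.

(i) By Theorem~\ref{local}(i) we can replace $\zeta'$ by the generic point of its orbit. If it lies on $s=0$ over the stratum of $\xi$, the claim is Theorem~\ref{local}(iii); for $n=0$ it just says that $F_\Phi\ne0$. Otherwise, since $B'/\bfG_m$ is proper over the base, $\zeta'$ specializes to an invariant point $\xi'$ over $\xi$ in a smaller stratum. This point is small. So $\inv(\xi')<\inv(\xi)$ by the first case, and $\inv(\zeta')\le\inv(\xi')$ by induction.

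(ii) The first claim follows by applying (i) to the generic point of $\zeta\times\bfG_m$. Let $\zeta\in V(\calJ_m)$. If $n=0$, then $I$ vanishes on its stratum. Otherwise the order at $\zeta$ is $m$, and we claim that $w$ is optimal there. This is clear for $n=1$. Suppose that $n\ge2$ and that a center $w'$ is strictly better.

Restrict to the closure of the stratum of $\zeta$. There the coefficients of positive deficit vanish, so we can deform to the normal cone of $w$ over the toric base. Lemma~\ref{arcs} gives a valuation $v$ on $\bfA^n_\oR$ with $v(\gta)\ge1$ and $A(v)\le|w'|$. By Proposition~\ref{lct}, $|w'|=|w|$, so $b'>b$. If $n=3$, then $v(x_i)\ge b'>b$ for all $i$, contradicting that proposition.

If $n=2$, then $v=w$, and $v$ is positive on all functions vanishing at $\zeta$. So $\zeta$ specializes to the generic point of $\Spec\oR$. Over that point $F$ has order less than $m$ outside the vertex, by Corollary~\ref{constr}(i). By semicontinuity of order, the same holds over $\zeta$. So $w$ is optimal at $\zeta$ after all.

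Finally, a trivial face deformation at $\zeta$ would give a small point of $B'$ with invariant at least $\inv(\xi)$, namely the generic point of the corresponding section. This contradicts (i).
\end{proof}

\subsection{Blowing up outside finitely many holes}

\subsubsection{Orbifolds}
A {\em toroidal orbifold} is a toroidal scheme $B$ with an action of a split torus $G$, such that $B^\circ=W^\circ\times G$, the stabilizers are finite, and there is an affine geometric quotient $B\to B/G$. Its {\em dimension} is $\dim W^\circ$, and we assume that this is at most four.

An invariant boundary point has height at most four. If it is not small, it is the generic point of a single orbit in a stratum which is open in the special fiber. We call such orbits {\em deep}. There are none in dimension at most three.

Let $I$ be an invariant finitely generated ideal whose restriction to $B^\circ$ defines a smooth subscheme $Z^\circ$, either empty or of pure codimension $l\in\{1,2,3\}$. Let $\iota_0$ be the invariant of a smooth subvariety of codimension $l$, or $(0,0,0)$ if $Z^\circ=\emptyset$. We call the closure $Z$ of $Z^\circ$ {\em transversal} if it is smooth over the toric charts of $B$.

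\subsubsection{One step}\label{step}
By Corollary~\ref{constr}, $\inv$ has a maximum $\iota$ on the small points. Assume that $\iota>\iota_0$. At a small point with invariant $\iota$ we have $\Delta\ne\emptyset$. Indeed, otherwise $w$ would be admissible at a point of $B^\circ$, which forces $m=1$ and at least $l$ weights equal to one.

By Theorem~\ref{prepared} and Proposition~\ref{usc}, the prepared centers at these points descend to the Zariski local rings and are compatible with generization. In each stratum, the set of these points has finitely many generic points. Let $\calJ_d$ consist of the functions whose germs at all these generic points lie in the $d$-th ideal of the prepared center. This filtration is invariant. By \S\ref{toroidal}, near each small point it is the prepared center or is trivial. So the closed invariant set where it fails to be an admissible center is a finite union of deep orbits.

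Delete these orbits and blow up $\calJ$. The result $B'$ is a toroidal orbifold for $G\times\bfG_m$ with the same $W^\circ$, and its quotient is proper over the quotient of what remains of $B$. The small points of $B'$ with invariant at least $\iota$ form a constructible invariant set. By Proposition~\ref{usc}(i), its generic points lie over deep orbits. Delete these finitely many orbits too, with their preimages. Now the maximum of $\inv$ is less than $\iota$.

\begin{theor}\label{sequence}
After finitely many steps as above, and deletion of finitely many further deep orbits, $Z$ is transversal. If $Z^\circ=\emptyset$, the transform of $I$ is then the unit ideal.
\end{theor}
\begin{proof}
By Lemma~\ref{wellorder}, after finitely many steps $\inv\le\iota_0$ at all small points. If $Z^\circ=\emptyset$, then $V(I)$ is a finite union of deep orbits, and we delete it.

Otherwise let $\xi\in Z$ be small, so $m=1$. Suppose that on the stratum $I$ has only $l'<l$ independent linear terms. Giving weight $1$ to the corresponding elements and weight $\frac12$ to the other coordinates shows that $\inv(\xi)>\iota_0$. So $I$ contains $l$ elements defining a transversal subscheme. It contains $Z$ and has the same dimension, so it equals $Z$ near $\xi$. We delete the locus where $Z$ is not transversal.
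\end{proof}

\subsubsection{Principalization}\label{princ}
Once $Z$ is transversal, its ordinary blowing up is again a toroidal orbifold. On it, $I$ is the product of the exceptional ideal and an ideal supported in the boundary. Applying Theorem~\ref{sequence} to the latter makes the pullback of $I$ invertible. We call this whole procedure the {\em principalization} of $I$. The orbits deleted at any stage of these constructions are the {\em holes}.

\begin{lem}\label{funct}
These constructions commute, up to trivial steps, with invariant open immersions and with log blowings up $B_1\to B$. In the latter case, the holes of $B_1$ map bijectively to the holes of $B$.
\end{lem}
\begin{proof}
The constructions are local, which gives the first claim. A log blowing up induces smooth maps of strata, so it preserves $\inv$ at small invariant points, by Theorem~\ref{local}(i). The pullback of a center is a center, and its blowing up is a log blowing up of $B'$. So it has no small points of invariant at least $\iota$ over the undeleted part of $B$. As in the proof of Proposition~\ref{usc}, this implies that the pulled back center is prepared. It also shows that $B_1$ has no holes over the undeleted part. Transversality is preserved by pullback too. Finally, $B_1\to B$ is an isomorphism near every deep orbit of $B$.
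\end{proof}

\section{Proofs of the main results}\label{lastsec}

\subsection{Removing the holes}

\subsubsection{Discs}
For a finite set $\Sigma\subset\bfP^1(C)$ containing $0,1,\infty$, let $\calD(\Sigma)$ be the set of maximal open discs in $C\setminus\Sigma$.

\begin{lem}\label{discs}
Fix such a set $\Sigma_0$, and let some open discs disjoint from it be called bad. Assume that $\calD(\Sigma)$ contains finitely many bad discs for every finite $\Sigma\supset\Sigma_0$. Then for some such $\Sigma$ it contains none.
\end{lem}
\begin{proof}
In each closed disc which has a bad maximal open subdisc, choose one and call it {\em preferred}. We claim that any bad disc $D$ contains a point $a_D$ with this property: whenever a closed disc $E\subset D$ contains $a_D$ and has a preferred subdisc, $a_D$ lies in that subdisc.

For any $a\in D$ the property fails for only finitely many $E$, since their preferred subdiscs belong to $\calD(\Sigma_0\cup\{a\})$. Suppose that it fails for every $a$, and let $E(a)$ be the largest disc for which it fails. For $a'\in E(a)$ we have $E(a')\subset E(a)$, strictly if $a'$ is in the preferred subdisc. By spherical completeness and Zorn's lemma there is a minimal $E(a)$. This is a contradiction.

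Let $\Sigma_{j+1}$ be obtained from $\Sigma_j$ by adding $a_D$ for all bad $D\in\calD(\Sigma_j)$. A bad disc in $\calD(\Sigma_{j+1})$ is strictly contained in a bad disc in $\calD(\Sigma_j)$. If the process does not stop, K\"onig's lemma gives a chain of bad discs $D_0\supsetneq D_1\supsetneq\cdots$, and they have a common point $a$. The closed disc spanned by $D_{j+1}$ contains $a_{D_j}$. Its preferred subdisc contains $a_{D_j}$, so it differs from $D_{j+1}$. These subdiscs are infinitely many bad members of $\calD(\Sigma_0\cup\{a\})$, a contradiction.
\end{proof}

\begin{theor}\label{orbifold}
Let $X$ be an integral proper flat $\calO$-scheme with $1\le d=\dim X_\eta\le3$. Then there is a toroidal orbifold whose quotient is a modification of $X$.
\end{theor}
\begin{proof}
{\em Step 1. A pencil.} The function field of $X_\eta$ is that of a hypersurface in $\bfP^d_{C(z)}$. By embedded resolution in dimension at most two \cite{CJS}, followed by blowings up of points, a sequence of blowings up of $\bfP^d_{C(z)}$ with regular irreducible centers makes the strict transform regular and its map to $X$ a morphism. Spread this out over $\bfP^1_C\setminus\Sigma_0$. For $\Sigma_0$ large enough, the centers and the final strict transform $X^\circ$ are smooth over $C$.

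Extending the ideals of the centers, we get blowings up
$$W_r\to\dots\to W_0=\bfP^1_\calO\times\bfP^d_\calO$$
along finitely generated ideals $I_0,\dots,I_{r-1}$. By \cite{RG}, after including one more ideal supported over $\Sigma_0$ and the special fiber, the closure of $X^\circ$ in $W_r$ maps to $X$. Let $I_r$ be a finitely generated extension to $W_r$ of the ideal of $X^\circ$.

For $\Sigma\supset\Sigma_0$, let $S_\Sigma$ be the stable model of $(\bfP^1,\Sigma)$, with boundary given by the special fiber and the marked sections. Starting with $B_\Sigma=S_\Sigma\times\bfP^d$, principalize the pullbacks of $I_0,\dots,I_{r-1}$ in turn. Each principalization provides a morphism to the next $W_j$. Then apply Theorem~\ref{sequence} to $I_r$. If no holes occur, the closure of $X^\circ\times G$ is a toroidal orbifold with proper quotient, as required. It remains to choose $\Sigma$.

{\em Step 2. Bad discs.} Let $D=\{v(z-z_0)>\rho\}$ be disjoint from $\Sigma_0$. Let $S_D$ be a small neighborhood of the origin of the special fiber in $\Spec\calO[(z-z_0)/\pi^\rho]$. Call $D$ {\em bad} if the same procedure for $S_D\times\bfP^d$ has a hole over the origin. By Lemma~\ref{funct}, this depends only on $D$.

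Consider a hole for $B_\Sigma$. It lies in an open stratum of the special fiber, so near it each $z-a$ with $a\in\Sigma\setminus\{\infty\}$ is a constant times an invariant unit. Hence the $z$-coordinates of all $\calO$-points through the hole lie in one disc $D\in\calD(\Sigma)$.

For any $D\in\calD(\Sigma)$, some log blowing up of $S_\Sigma$ contains $S_D$ as an open subscheme. So by Lemma~\ref{funct}, $D$ arises from a hole for $B_\Sigma$ if and only if $D$ is bad. There are finitely many holes for each $\Sigma$. Thus Lemma~\ref{discs} applies and gives a $\Sigma$ with no holes.
\end{proof}

\subsection{Removing the stabilizers}
We use torification, introduced in \cite{AdJ} and extended to diagonalizable groups in \cite{AT1}. We include the argument to see that the result is log smooth over $\calO$.

\begin{prop}\label{torify}
Let $B$ be a toroidal orbifold with $B/G$ proper over $\calO$. Then there is a modification $Y\to B/G$, trivial over $W^\circ$, such that $Y$ is log smooth over $\calO$ with boundary $Y\setminus W^\circ$.
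\end{prop}
\begin{proof}
For a character $\chi$ of $G$, let $I_\chi$ be the ideal generated by the semi-invariants of character $\chi$. There are finitely many such ideals, since the stabilizers have bounded order, and they are trivial on $B^\circ$. Let $Y$ be the quotient by $G$ of the normalized blowing up of their product.

Near an orbit in the special fiber choose a chart $P$ consisting of semi-invariants, semi-invariant equations $t_1,\dots,t_l$ of the orbit in its stratum, and semi-invariant units giving coordinates on the orbit. They define an equivariant \'etale morphism to $\Spec\calO[P\oplus\bfN^l\oplus\bfZ^g]$ which maps the orbit isomorphically. By Luna's fundamental lemma for diagonalizable groups \cite{AT2}, it is locally the pullback of an \'etale morphism of quotients. So we can work in this toric chart, where the $I_\chi$ are monomial.

Let $Q$ be the monoid of monomials regular at a point $y$ of the normalized blowing up, and let $\nu_\chi$ be a monomial of character $\chi$ generating $I_\chi$ at $y$. Let $J$ be the set of $i$ for which the strict transform of $t_i=0$ contains $y$. As $I_\chi$ is generically trivial on $t_i=0$, the $\nu_\chi$ and the units of $Q$ have degree zero in the $t_i$ with $i\in J$.

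Let $\chi_i$ be the character of $t_i$. For $i\in J$, the identity
$$\frac{t_i\nu}{\nu_\chi}=\frac{t_i}{\nu_{\chi_i}}\cdot\frac{\nu_{\chi_i}\nu}{\nu_\chi}$$
removes $t_i$ from the generators of the blown up chart. Hence $Q=Q_0\oplus\bfN^J$, where $\bfN^J$ is generated by the invariants $t_i/\nu_{\chi_i}$ and the boundary is the toric boundary of $Q_0$. The quotient is $\Spec\calO[Q_0^G]\times\bfA^J$, which is log smooth.
\end{proof}

\subsection{Polystable models}

\subsubsection{Subdivision}\label{subdiv}
Any log smooth $\calO$-variety has a polystable log modification. For a vertical log structure this is \cite[Theorem 5.2.16]{ALPT}. In general it follows by applying, to a noetherian approximation, the main theorem of \cite{ALT}: a map of rational conical complexes becomes semistable after an alteration of the base and a subdivision of the pullback.

\subsubsection{Change of the ground field}\label{descent}
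Let $K$ be any algebraically closed field with a valuation ring $\calO_K$ of height one and residue characteristic at least five. Embed it into a field $C$ as in Section~\ref{torsec}. Let $X$ be defined over $\calO_K$, and suppose that $X_\calO$ has a polystable modification. It descends, with its \'etale charts, to a finitely generated $\calO_K$-subalgebra $R\subset\calO$. Over some non-empty open subset of $\Spec R_K$, the constants in the charts are non-zero and the morphism is birational on fibers.

By model completeness of algebraically closed valued fields \cite{Rob}, $R$ has an $\calO_K$-point whose generic point lies in this subset. Specializing at it gives a polystable modification of $X$. The property of being an isomorphism on the generic fiber is preserved in the same way. So it suffices to prove Theorems~\ref{main} and \ref{cofinal} over $C$.

\begin{proof}[Proof of Theorem~\ref{main}]
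The case $\dim X_\eta=0$ is trivial. By Nagata's theorem we can assume that $X$ is proper. Now apply Theorem~\ref{orbifold}, Proposition~\ref{torify} and \S\ref{subdiv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cofinal}]
By \cite[Theorem 5.2.13]{ALPT}, a log modification $B$ of the given polystable model has Zariski log structure, so it is toroidal with $B^\circ=X_\eta$. By \cite{RG}, the blowing up of $B$ along some ideal $I$ supported in the special fiber dominates $X$. Principalize $I$ as in \S\ref{princ}. There are no holes, because the dimension is at most three. Conclude by Proposition~\ref{torify} and \S\ref{subdiv}. None of these operations changes $X_\eta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lu}]
We can assume that the space is a connected affinoid $M$ with \'etale coordinates. By \cite{Elk}, $M$ is an affinoid domain in the analytification of an integral affine variety. Apply Theorem~\ref{main} to a proper model of a compactification. We get a polystable $Y$ whose generic fiber agrees with the variety on a non-empty open set $h\ne0$.

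For $\varepsilon\in|K^\times|$, the domain $M_\varepsilon=M\cap\{|h|\ge\varepsilon\}$ is the generic fiber of an open formal subscheme of an admissible blowing up of $Y$. By Theorem~\ref{cofinal} it has a polystable formal model.

Translations of the coordinates by small $t$ lift to automorphisms $g_t$ of $M$. For each Berkovich point $x$, the power series $t\mapsto h(g_tx)$ is non-zero. So the open sets $g_t^{-1}\{|h|>\varepsilon\}$ cover $M$. By compactness, finitely many of the domains $g_t^{-1}M_\varepsilon$ cover $M$.
\end{proof}

\begin{thebibliography}{ATW24}

\bibitem[AdJ97]{AdJ} D. Abramovich and A. J. de Jong, {\em Smoothness, semistability, and toroidal geometry}, J. Algebraic Geom. 6 (1997).

\bibitem[AQS25]{AQS} D. Abramovich, M. H. Quek and B. Schober, {\em Torus actions, weighted blow-ups, and desingularization of plane curves}, arXiv:2507.01232.

\bibitem[AT17]{AT1} D. Abramovich and M. Temkin, {\em Torification of diagonalizable group actions on toroidal schemes}, J. Algebra 472 (2017).

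\bibitem[AT18]{AT2} D. Abramovich and M. Temkin, {\em Luna's fundamental lemma for diagonalizable groups}, Algebr. Geom. 5 (2018).

\bibitem[ATW20]{ATWrel} D. Abramovich, M. Temkin and J. W{\l}odarczyk, {\em Relative desingularization and principalization of ideals}, arXiv:2003.03659.

\bibitem[ATW24]{ATW} D. Abramovich, M. Temkin and J. W{\l}odarczyk, {\em Functorial embedded resolution via weighted blowings up}, Algebra Number Theory 18 (2024).

\bibitem[ALPT18]{ALPT} K. Adiprasito, G. Liu, I. Pak and M. Temkin, {\em Log smoothness and polystability over valuation rings}, arXiv:1806.09168.

\bibitem[ALT18]{ALT} K. Adiprasito, G. Liu and M. Temkin, {\em Semistable reduction in characteristic 0}, arXiv:1810.03131.

\bibitem[CJS20]{CJS} V. Cossart, U. Jannsen and S. Saito, {\em Desingularization: invariants and strategy}, Lecture Notes in Math. 2270, Springer, 2020.

\bibitem[CP19]{CP} V. Cossart and O. Piltant, {\em Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).

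\bibitem[dJ96]{dJ} A. J. de Jong, {\em Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[DM69]{DM} P. Deligne and D. Mumford, {\em The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES 36 (1969).

\bibitem[ELM04]{ELM} L. Ein, R. Lazarsfeld and M. Musta\c{t}\u{a}, {\em Contact loci in arc spaces}, Compos. Math. 140 (2004).

\bibitem[Elk73]{Elk} R. Elkik, {\em Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ec. Norm. Sup. 6 (1973).

\bibitem[Epp73]{Epp} H. Epp, {\em Eliminating wild ramification}, Invent. Math. 19 (1973).

\bibitem[Hir67]{Hir} H. Hironaka, {\em Characteristic polyhedra of singularities}, J. Math. Kyoto Univ. 7 (1967).

\bibitem[Kaw17]{Kaw} M. Kawakita, {\em Divisors computing the minimal log discrepancy on a smooth surface}, Math. Proc. Cambridge Philos. Soc. 163 (2017).

\bibitem[KKMS73]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, {\em Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

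\bibitem[McQ20]{McQ} M. McQuillan, {\em Very functorial, very fast, and very easy resolution of singularities}, Geom. Funct. Anal. 30 (2020).

\bibitem[Moh87]{Moh} T. T. Moh, {\em On a stability theorem for local uniformization in characteristic $p$}, Publ. RIMS 23 (1987).

\bibitem[MB12]{MB} L. Moret-Bailly, {\em An extension of Greenberg's theorem to general valuation rings}, Manuscripta Math. 139 (2012).

\bibitem[PS26]{PS} A. Perry and S. Schreieder, {\em Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[PP15]{PP} J. Poineau and A. Pulita, {\em Continuity and finiteness of the radius of convergence of a $p$-adic differential equation via potential theory}, J. Reine Angew. Math. 707 (2015).

\bibitem[Pop86]{Pop} D. Popescu, {\em General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986).

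\bibitem[Que20]{Quek} M. H. Quek, {\em Logarithmic resolution via weighted toroidal blow-ups}, arXiv:2005.05939.

\bibitem[RG71]{RG} M. Raynaud and L. Gruson, {\em Crit\`eres de platitude et de projectivit\'e}, Invent. Math. 13 (1971).

\bibitem[Rob56]{Rob} A. Robinson, {\em Complete theories}, North-Holland, 1956.

\bibitem[Ros61]{Ros} M. Rosenlicht, {\em On quotient varieties and the affine embedding of certain homogeneous spaces}, Trans. Amer. Math. Soc. 101 (1961).

\bibitem[Tem17a]{altered} M. Temkin, {\em Altered local uniformization of Berkovich spaces}, Israel J. Math. 221 (2017).

\bibitem[Tem17b]{tame} M. Temkin, {\em Tame distillation and desingularization by $p$-alterations}, Ann. of Math. 186 (2017).

\bibitem[W{\l}o22]{Wlo} J. W{\l}odarczyk, {\em Functorial resolution by torus actions}, arXiv:2203.03090.

\bibitem[Zhu17]{Zhu} Z. Zhu, {\em Log canonical thresholds in positive characteristic}, Math. Z. 287 (2017).

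\end{thebibliography}

\end{document}
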